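\documentclass[twoside,12pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathord{\mathbb R}}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Figures of equilibrium]
{Figures of equilibrium and the sharp limits of Maclaurin and Roche}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A figure of equilibrium is a bounded open set in $\R^n$ $(n\geq2)$ whose
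Newtonian potential agrees with a quadratic polynomial on its boundary. Such
sets need not be ellipsoids. We prove that ellipsoids nevertheless decide
whether equilibrium is possible, provided the positive eigenvalues of the
external field are all equal. In particular, a homogeneous self-gravitating
liquid of arbitrary shape cannot rotate rigidly faster than the fastest
Maclaurin spheroid: $\omega^2\leq0.4493\ldots\pi G\rho$, with equality only for
that spheroid. This is the sharp form of the bounds of Poincar\'e and Crudeli.
The limits of Roche and Jeans for tidal disruption, and the limit of Moore and
Saffman for a strained vortex patch, likewise hold without the assumption of an
ellipsoidal shape. No regularity, symmetry or connectedness is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A bounded open set $D$ in $\R^n$ is called a {\it figure of equilibrium} for a
symmetric matrix $B$ if, for some vector $a$,
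\begin{equation}
\label{eq:intro:1}
V(D)(x)+\tfrac12\,(x\cdot Bx)+(a\cdot x)=\text{const}
\end{equation}
on the boundary of each component of $D$. Here $V(D)$ is the Newtonian
potential, $\Delta V(D)=-\chi_D$, and the constant may depend on the component.
Equation \eqref{eq:intro:1} describes a homogeneous liquid held together by its
own attraction in a centrifugal or tidal field. In the plane it describes a
steady vortex patch in a linear flow.

When $\tr B=1$ and $D$ is connected, the maximum principle extends
\eqref{eq:intro:1} to all of $D$. The potential is then a quadratic polynomial
inside the body, which is the property that characterizes complements of null
quadrature domains (see Karp and Margulis \cite{KM}). This case is completely
understood. Bounded bodies with this property are ellipsoids, by theorems of
Dive \cite{Di}, Nikliborc \cite{Ni2}, and Friedman and Sakai \cite{FS}. For
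unbounded bodies, convexity was proved in \cite{KM} with the help of
\cite{CKS}, and the classification was completed by Eberle, Figalli and Weiss
\cite{EFW}.

For other values of the trace this rigidity is lost. A liquid of density $\rho$
which rotates with angular velocity $\omega$ corresponds to
\begin{equation}
\label{eq:intro:2}
B=\frac{\omega^2}{4\pi G\rho}\,\diag(1,1,0),
\end{equation}
where $G$ is the gravitational constant. Besides the ellipsoids of Maclaurin and
Jacobi there are the pear-shaped figures of Poincar\'e and Lyapunov, rings and
double bodies \cite{Li}. Many further families have been found numerically
\cite{AKM,EH}, and a classification seems out of reach. The basic question is
then {\it for which fields an equilibrium can exist at all}.

For ellipsoids the answer is classical \cite{Cha}: $\omega^2/(\pi G\rho)$ is
at most $0.4493\ldots$, the largest value along the Maclaurin sequence. For
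general figures Poincar\'e proved in 1885 that $\omega^2<2\pi G\rho$ (see
\cite{Po}). Crudeli \cite{Cr} lowered the bound to $\pi G\rho$ for convex
figures, and Nikliborc \cite{Ni1} removed the convexity assumption. We know of
no earlier determination of the best constant. The situation is similar for the
tidal limits of Roche and Jeans \cite[Ch.~8]{Cha}, and for the largest strain
that a vortex patch can withstand, found by Moore and Saffman \cite{MS}. Each
of these was computed under the assumption that the body is an ellipsoid.

Our main result (Theorem \ref{thm:main}) shows that all these limits hold for
bodies of any shape. If the positive eigenvalues of $B$ are equal to one
another, and $B$ admits a figure of equilibrium, then it admits an ellipsoidal
one. At the limit the figure is unique up to translation and dilation, and it is
an ellipsoid. The hypothesis holds in the four problems above. We also show that
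every figure is an ellipsoid when $B\leq0$ or $\tr B>1$. For multiples of the
identity in the plane this is due to G\'omez-Serrano, Park, Shi and Yao
\cite{GPSY}, who also allow different constants on the boundaries of holes; for
$B=0$ see Fraenkel \cite{Fr}.

The proof compares two quantities along the chords of $D$. By the tensor virial
identity \cite{Cha}, the integral of the pressure is determined by the inertia
of $D$ and by a chord integral $\tau(\theta)$, which depends on a direction
$\theta$. On the other hand, the pressure vanishes at both ends of every chord,
and this gives a lower bound for $\tau(\theta)$ which is exact for every
ellipsoid in every direction. Together they reduce the problem to finitely many
convex inequalities for the axes of an ellipsoid. The averaging of
one-dimensional inequalities over directions is in the spirit of Davies' proof
of Hardy's inequality \cite{Da}. We also use an upper bound for $\tau$, which
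comes from Steiner symmetrization. Its use was suggested to us by Mortazavi's
work on Eshelby's conjecture \cite{Mo}, where the deviation of a body from an
ellipsoid is measured by means of chords.

One case is left open. If $B$ has two different positive eigenvalues, we obtain
only the necessary condition in which they are replaced by their mean, and we do
not claim that it is sharp. This occurs for a satellite whose mass is comparable
to that of its planet.

The paper is arranged as follows. Section \ref{sec:background} recalls the
potential of an ellipsoid and derives the virial identity for arbitrary open
sets. Section \ref{sec:chords} contains the chord inequalities. In Section
\ref{sec:geometric} we prove the main theorem and apply it to the classical
problems.

\section{Background and notions}
\label{sec:background}

We write $(x\cdot y)$ for the scalar product, $x\otimes y$ for the matrix
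$(x_iy_j)$, and $\av{f}$ for the mean value of a function $f(\theta)$ over the
unit sphere, whose area is $\sigma_n$. The potential of a bounded open set $D$
is $V(D)=J*\chi_D$, where $-\Delta J=\delta$. It belongs to $C^1(\R^n)$, and
\begin{equation}
\label{eq:force}
\nabla V(D)(x)=\frac1{\sigma_n}\int_D\frac{y-x}{|y-x|^n}\,dy .
\end{equation}
A figure of equilibrium is always understood to be nonempty. Its translates and
dilates are figures for the same $B$, with another vector $a$.

\subsection{Ellipsoidal Figures}

Choose coordinates in which $B=\diag(b_1,\dots,b_n)$. For $y\in(0,\infty)^n$ put
\begin{equation}
\label{eq:Phi}
\Phi_i(y)=\av{\frac{\theta_i^2}{y_1\theta_1^2+\dots+y_n\theta_n^2}},
\qquad F_i(y)=\Phi_i(y)-\frac{b_i}{y_i}.
\end{equation}

\begin{proposition}
\label{prop:ellipsoid}
The ellipsoid $E(y)=\{x:\sum y_ix_i^2<1\}$ is a figure of equilibrium for $B$
whenever $F_1(y)=\dots=F_n(y)$.
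\end{proposition}

\begin{proof}
We repeat Newton's argument. Let $x\in E(y)$ and $Y=\diag(y_1,\dots,y_n)$. The
chord $\{x+t\theta\}\cap E(y)$ has its midpoint at
$t=-(\theta\cdot Yx)/(\theta\cdot Y\theta)$. Writing \eqref{eq:force} in polar
coordinates about $x$ and pairing opposite directions, we get
\[
\nabla V(E(y))(x)=-\av{\theta\,\frac{(\theta\cdot Yx)}{(\theta\cdot Y\theta)}} .
\]
Thus $\partial_iV(E(y))=-y_i\Phi_i(y)x_i$, and in $E(y)$
\[
V(E(y))+\tfrac12(x\cdot Bx)=\text{const}-\tfrac12\sum_i F_i(y)\,y_ix_i^2 .
\]
This is constant on the boundary if the $F_i(y)$ are equal.
\end{proof}

\begin{lemma}
\label{lem:Phi}
The function $\Phi_i$ is positive, homogeneous of degree $-1$, strictly convex,
and symmetric in the variables $y_j$, $j\ne i$. Moreover,
\begin{enumerate}
\item[{\rm (i)}] $\Phi_i(y)-\Phi_j(y)$ has the sign of $y_j-y_i$;
\item[{\rm (ii)}] if $\sum y_i=1-\tr B$, then
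\begin{equation}
\label{eq:sum}
\sum_i y_i\,\bigl(F_i(y)-1\bigr)=0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Homogeneity and symmetry are clear. Strict convexity follows from that of
$s\mapsto1/s$, since $\sum(y_j-y_j')\theta_j^2\ne0$ almost everywhere when
$y\ne y'$. Let $q=\sum y_l\theta_l^2$, and let $q^*$ be obtained from $q$ by
exchanging $\theta_i$ and $\theta_j$. Then
\[
\Phi_i-\Phi_j=\frac12\av{(\theta_i^2-\theta_j^2)\Bigl(\frac1q-\frac1{q^*}\Bigr)}
=\frac{y_j-y_i}2\av{\frac{(\theta_i^2-\theta_j^2)^2}{qq^*}},
\]
which gives (i). Part (ii) follows from $\sum y_i\Phi_i=1$.
\end{proof}

\subsection{The Pressure and the Virial Identity}

Let $D$ be a figure of equilibrium for $B$, and let $U$ denote the left hand
side of \eqref{eq:intro:1}.

\begin{definition}
The {\it pressure} of $D$ is the function $p$ which vanishes outside $D$, and
equals $U-c$ in a component on whose boundary $U=c$. We set $\Pi=\int p\,dx$.
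\end{definition}

The function $U$ is Lipschitz on a ball containing $\overline D$, and $p$
vanishes on the boundary of every component. Hence $p$ is Lipschitz in $\R^n$,
and $\nabla p=\chi_D\nabla U$ almost everywhere. In $D$ it is smooth and
satisfies
\[
-\Delta p=1-\tr B .
\]
By the maximum principle, $p$ has the sign of $1-\tr B$ at every point of $D$.
In particular so does $\Pi$. The truncation $\sgn(p)(|p|-\varepsilon)^+$ has
compact support in $D$. Using it as a test function and letting
$\varepsilon\to0$, we find
\begin{equation}
\label{eq:energy}
\int|\nabla p|^2dx=(1-\tr B)\,\Pi .
\end{equation}

We place the centroid of $D$ at the origin and put $M=\int_Dx\otimes x\,dx$. For
a unit vector $\theta$ define the {\it chord integral}
\begin{equation}
\label{eq:tau}
\tau(\theta)=\frac14\int_D\int_{\R}|s|\,\chi_D(x+s\theta)\,ds\,dx .
\end{equation}
It is positive and bounded. The following is the virial identity of
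Chandrasekhar and Lebovitz (see \cite[Ch.~2]{Cha}), written in terms of chords.

\begin{proposition}
\label{prop:virial}
Every figure of equilibrium satisfies
\begin{equation}
\label{eq:virial}
\av{\tau(\theta)\,\theta\otimes\theta}=\Pi\, I+MB .
\end{equation}
\end{proposition}

\begin{proof}
Since $p$ is Lipschitz with compact support,
$\int x\otimes\nabla p\,dx=-\Pi I$. The centroid is at the origin, so the vector
$a$ does not contribute, and
\[
-\Pi I=\int_Dx\otimes\nabla V(D)\,dx+MB .
\]
By \eqref{eq:force} and the symmetry between $x$ and $y$,
\[
\int_Dx\otimes\nabla V(D)\,dx
=-\frac1{2\sigma_n}\int_D\int_D\frac{(y-x)\otimes(y-x)}{|y-x|^n}\,dy\,dx .
\]
Substitute $y=x+s\theta$ with $s\in\R$ and $|\theta|=1$. Each $y\neq x$ is
obtained twice, and the right hand side becomes
$-\av{\tau\,\theta\otimes\theta}$.
\end{proof}

\section{Chords and the pressure}
\label{sec:chords}

In this section we enclose $\tau$ between two functions of the form
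$1/(\theta\cdot A\theta)$. We begin on a single line. For a bounded open set
$S\subset\R$ of measure $L$ put
\[
m(t)=\frac12\int_S\sgn(t-s)\,ds,\qquad
\tau_S=\frac14\int_S\int_S|s-t|\,ds\,dt .
\]
The function $m$ increases from $-L/2$ to $L/2$, and $m'=\chi_S$ almost
everywhere.

\begin{lemma}
\label{lem:line}
For every real $c$,
\begin{equation}
\label{eq:line:1}
\int_Sm^2\,dt\leq\tau_S\leq\int_S(t-c)^2dt .
\end{equation}
If $f$ is Lipschitz on $\R$ and vanishes outside $S$, then
\begin{equation}
\label{eq:line:2}
\int f\,dt=-\int_Sf'm\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The map $m$ carries Lebesgue measure on $S$ to Lebesgue measure on
$[-L/2,L/2]$. Therefore $\int_Sm=0$, and both $\int_Sm^2$ and
$\frac14\int_S\int_S|m(s)-m(t)|$ equal $L^3/12$. Since
$|m(s)-m(t)|\leq|s-t|$, the first inequality follows. Next,
$|s-t|=(t-s)\sgn(t-s)$ gives
\[
\tau_S=\int_St\,m\,dt=\int_S(t-c)\,m\,dt
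\leq\Bigl(\int_S(t-c)^2dt\Bigr)^{1/2}\tau_S^{1/2},
\]
which is the second inequality. Finally $f=fm'$ almost everywhere, and $f'=0$
almost everywhere outside $S$, so \eqref{eq:line:2} is an integration by parts.
\end{proof}

Let now $D$ be a figure of equilibrium with $\tr B\ne1$, so that $\Pi\neq0$.
The matrix
\[
\Gamma=\frac1{\Pi^2}\int\nabla p\otimes\nabla p\,dx
\]
is positive definite, because $p$ has compact support. By \eqref{eq:energy},
\begin{equation}
\label{eq:trace}
\Pi\,\tr\Gamma=1-\tr B .
\end{equation}

\begin{proposition}
\label{prop:chords}
For every unit vector $\theta$,
\begin{equation}
\label{eq:sandwich}
\frac1{(\theta\cdot\Gamma\theta)}\leq\tau(\theta)\leq
\frac1{(\theta\cdot M^{-1}\theta)} .
\end{equation}
If the first inequality is an equality for almost every $\theta$, then $D$ is an
ellipsoid.
\end{proposition}

\begin{proof}
For $z\perp\theta$ let $S(z)=\{t:z+t\theta\in D\}$. By Fubini's theorem,
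$\tau(\theta)=\int_{\theta^\perp}\tau_{S(z)}\,dz$. Let $m_\theta(z+t\theta)$ be
the function $m(t)$ of the set $S(z)$. Integrating \eqref{eq:line:2} and the
first inequality of \eqref{eq:line:1} over $z$, we obtain
\begin{equation}
\label{eq:CS}
\Pi^2=\Bigl(\int_Dm_\theta\,\partial_\theta p\,dx\Bigr)^2
\leq\int_Dm_\theta^2\,dx\int_D(\partial_\theta p)^2dx
\leq\tau(\theta)\,\Pi^2\,(\theta\cdot\Gamma\theta).
\end{equation}
This is the lower bound. If $(v\cdot\theta)=1$, then $(v\cdot x)=t+(v\cdot z)$
for $x=z+t\theta$, so the second inequality of \eqref{eq:line:1} gives
\begin{equation}
\label{eq:upper}
\tau(\theta)\leq\int_D(v\cdot x)^2dx=(v\cdot Mv).
\end{equation}
The choice $v=M^{-1}\theta/(\theta\cdot M^{-1}\theta)$ yields the upper bound.

Suppose that equality holds in \eqref{eq:CS} for some $\theta$. Then there is a
constant $\kappa\ne0$ such that $\partial_\theta p=-\kappa m_\theta$ almost
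everywhere in $D$. Both sides are continuous along the sections of $D$, so for
almost every $z$ the identity holds at all points of $S(z)$. This has two
consequences. First, $\partial_\theta^2p=-\kappa$ almost everywhere in $D$, and
hence everywhere in $D$. Second, almost every line parallel to $\theta$ meets
$D$ in at most one interval. Indeed, by Rolle's theorem $m_\theta$ has a zero
in each interval of $S(z)$, while $m_\theta$ is strictly increasing on $S(z)$.

Suppose now that this happens for almost every $\theta$. If $D$ had two
components, then for an open set of directions an open set of lines would meet
both, contrary to the second consequence. So $D$ is connected. By the first
consequence the Hessian of $p$ is constant, and $p$ coincides in $D$ with a
quadratic polynomial $q$. Since $p\ne0$ in $D$ and $p=0$ on $\partial D$, the set
$D$ is a bounded component of $\{q\ne0\}$. Then $q$ has a local extremum in $D$.
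Its Hessian is definite, for otherwise $q$ would be constant along a line
through that point. Thus $D$ is an ellipsoid.
\end{proof}

\begin{remark}
The inequality between the outer terms of \eqref{eq:sandwich} gives
$\tr M^{-1}\leq\tr\Gamma$. In the plane this is Nicolai's bound for the
torsional rigidity (see \cite{PS}). What matters below is that the gravitational
quantity $\tau$ lies between them in each direction separately.
\end{remark}

\section{Geometric properties of figures of equilibrium}
\label{sec:geometric}

For a symmetric matrix $B$, let $\overline B$ be the matrix with the same
eigenvectors in which each positive eigenvalue is replaced by the arithmetic
mean of the positive eigenvalues, counted with multiplicity. Thus
$\overline B=B$ exactly when the positive eigenvalues, if any, are all equal.

\begin{theorem}
\label{thm:main}
Let $B$ be a real symmetric $n\times n$ matrix, $n\geq2$.
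\begin{enumerate}
\item[{\rm (i)}] If $B\leq0$ or $\tr B>1$, then every figure of equilibrium for
$B$ is an ellipsoid.
\item[{\rm (ii)}] If $B$ admits a figure of equilibrium, then $\overline B$
admits an ellipsoidal figure of equilibrium.
\item[{\rm (iii)}] Suppose that $\overline B=B$, and that $B$ has both a
positive and a non-positive eigenvalue. Then there is a largest number
$t^*>0$ such that $t^*B$ admits an ellipsoidal figure. For $t>t^*$ the matrix
$tB$ admits no figure of equilibrium. For $t=t^*$ the figure is unique up to
translation and dilation.
\end{enumerate}
\end{theorem}

We keep coordinates in which $B$ is diagonal, and write
\[
P=\{i:b_i>0\},\qquad N=\{j:b_j\leq0\}.
\]
When $N\neq\emptyset$, let
\[
\C(B)=\Bigl\{y\in(0,\infty)^n:\ \sum_{i=1}^ny_i=1-\tr B,\quad
F_j(y)\leq1\ \text{ for all } j\in N\Bigr\}.
\]
The functions $F_j$, $j\in N$, are strictly convex, so $\C(B)$ is convex. It
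depends on the positive eigenvalues only through their sum, and therefore
$\C(B)=\C(\overline B)$. We call a point $y\in\C(B)$ {\it strict} if $F_j(y)<1$
for all $j\in N$.

The proof has two steps. Every figure produces a point of $\C(B)$, and every
point of $\C(\overline B)$ can be moved to a solution of the equations for an
ellipsoid.

\subsection{From a Figure to a Convex Set}

\begin{lemma}
\label{lem:point}
Let $N\ne\emptyset$ and let $D$ be a figure of equilibrium for $B$. Then
$\tr B<1$, and
\[
y=\Pi\,(\Gamma_{11},\dots,\Gamma_{nn})
\]
belongs to $\C(B)$. This point is strict unless $D$ is a translate of a dilate
of $E(y)$.
\end{lemma}

\begin{proof}
For $j\in N$ the corresponding diagonal entry of \eqref{eq:virial} is
\begin{equation}
\label{eq:jj}
\av{\theta_j^2\,\tau}+|b_j|\,M_{jj}=\Pi .
\end{equation}
Hence $\Pi>0$, that is, $\tr B<1$. By \eqref{eq:trace}, $\sum y_i=1-\tr B$.

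Apply \eqref{eq:upper} with $v=\theta=e_j$, and then \eqref{eq:sandwich}. This
gives
\[
M_{jj}\geq\tau(e_j)\geq\frac1{\Gamma_{jj}}=\frac\Pi{y_j}.
\]
The mean of $(\theta\cdot\Gamma\theta)$ over the $2^n$ changes of sign of the
coordinates of $\theta$ is $\sum\Gamma_{ii}\theta_i^2$. So \eqref{eq:sandwich}
and Jensen's inequality give
\begin{equation}
\label{eq:jensen}
\av{\theta_j^2\,\tau}\geq\av{\frac{\theta_j^2}{(\theta\cdot\Gamma\theta)}}
\geq\av{\frac{\theta_j^2}{\sum\Gamma_{ii}\theta_i^2}}=\Pi\,\Phi_j(y).
\end{equation}
Inserting both bounds in \eqref{eq:jj} and dividing by $\Pi$, we get
$F_j(y)\leq1$.

If $F_j(y)=1$ for some $j\in N$, then both inequalities in \eqref{eq:jensen} are
equalities. By the first one and Proposition \ref{prop:chords}, $D$ is an
ellipsoid $\{x:(x\cdot Yx)<1\}$ with $Y$ positive definite. By the second one,
$\Gamma$ is diagonal. For this ellipsoid $p$ is a multiple of $1-(x\cdot Yx)$
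and $M$ is a multiple of $Y^{-1}$. Therefore $\Gamma$ is a multiple of $YMY$,
and so of $Y$. Thus $D$ is a dilate of $E(y)$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:main}} (i).
If $B\leq0$, then $N$ contains all the indices, and by \eqref{eq:sum} no point
of $\C(B)$ is strict. By Lemma \ref{lem:point}, $D$ is an ellipsoid.

If $\tr B>1$, then $\Pi<0$. Multiply \eqref{eq:virial} by $M^{-1}$ and take the
trace. By the upper bound in \eqref{eq:sandwich},
\[
\Pi\,\tr M^{-1}+\tr B=\av{\tau(\theta)\,(\theta\cdot M^{-1}\theta)}\leq1 .
\]
In view of \eqref{eq:trace} and $\Pi<0$, this means $\tr M^{-1}\geq\tr\Gamma$.
But $M^{-1}\leq\Gamma$ by \eqref{eq:sandwich}, so $M^{-1}=\Gamma$. Hence both
inequalities in \eqref{eq:sandwich} are equalities, and $D$ is an ellipsoid.
\hfill$\square$

\subsection{From the Convex Set to an Ellipsoid}

In this subsection $P$ and $N$ are nonempty, and $b_i=\beta>0$ for all $i\in P$.
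Let $\C_0(B)$ consist of those $y\in\C(B)$ whose coordinates $y_i$, $i\in P$,
have a common value, which we denote by $s(y)$. The set $\C(B)$ is convex and
invariant under permutations of these coordinates. So replacing them by their
mean maps $\C(B)$ into $\C_0(B)$.

\begin{lemma}
\label{lem:compact}
If $y\in\C_0(B)$, then $y_j>s(y)$ for all $j\in N$. For $0<t_0\leq t_1$, the set
\[
\{(t,y):\ t_0\leq t\leq t_1,\ y\in\C_0(tB)\}
\]
is a compact subset of $(0,\infty)^{n+1}$.
\end{lemma}

\begin{proof}
Let $y\in\C_0(B)$. The numbers $F_i(y)$, $i\in P$, are equal, so \eqref{eq:sum}
gives
\begin{equation}
\label{eq:P}
F_i(y)\geq1\quad\text{for } i\in P .
\end{equation}
If $y_j\leq s(y)$ for some $j\in N$, then by Lemma \ref{lem:Phi}\,(i)
\[
F_j(y)\geq\Phi_j(y)\geq\Phi_i(y)>F_i(y)\geq1,
\]
which is a contradiction.

The set in the lemma is bounded and relatively closed in $(0,\infty)^{n+1}$. So
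it suffices to bound $s(y)$ from below. For $j\in N$ we have
$1\geq\Phi_j(y)\geq1/(n\max_ly_l)$, so some coordinate $y_l$ is at least $1/n$.
For $i\in P$ and $s=s(y)$, inequality \eqref{eq:P} for the matrix $tB$ then gives
\[
t_0\beta\leq s\,\Phi_i(y)\leq
\av{\min\Bigl(1,\frac{ns}{\theta_l^2}\Bigr)} .
\]
The right hand side tends to zero with $s$, and the lower bound follows.
\end{proof}

\begin{lemma}
\label{lem:solve}
If $\C(B)\neq\emptyset$, then there is $y\in\C_0(B)$ with
$F_1(y)=\dots=F_n(y)=1$.
\end{lemma}

\begin{proof}
The set $\C_0(B)$ is nonempty and compact. Let $y$ maximize $s$ on it, and
suppose that $F_j(y)<1$ for some $j\in N$. Let $y'$ be obtained from $y$ by
replacing the coordinates with indices in $P\cup\{j\}$ by their mean. Since
$y_j>s(y)$, this increases the coordinates with indices in $P$.

For $l\in N\setminus\{j\}$, the function $F_l$ is convex, and symmetric in the
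coordinates that were averaged. Hence $F_l(y')\leq F_l(y)\leq1$, and $F_l\leq1$
on the segment from $y$ to $y'$. Near $y$ we also have $F_j<1$. Therefore
$y+\varepsilon(y'-y)$ belongs to $\C_0(B)$ for small $\varepsilon>0$, contrary
to the choice of $y$.

Thus $F_j(y)=1$ for all $j\in N$. The remaining $F_i(y)$ are equal to one
another, so they equal $1$ by \eqref{eq:sum}.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:main}} (ii).
Let $B$ be an arbitrary symmetric matrix with a figure $D$. If $N=\emptyset$,
then $\overline B$ is a multiple of the identity, and a ball is a figure for it.
If $P=\emptyset$, then $\overline B=B$, and $D$ is an ellipsoid by part (i).
Otherwise $\C(\overline B)=\C(B)$ is nonempty by Lemma \ref{lem:point}. Lemma
\ref{lem:solve} and Proposition \ref{prop:ellipsoid} now give an ellipsoidal
figure for $\overline B$.
\hfill$\square$

\vskip 3mm
\noindent\textit{Proof of Theorem \ref{thm:main}} (iii).
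Let $T=\{t>0:\C(tB)\ne\emptyset\}$. By Lemmas \ref{lem:point} and
\ref{lem:solve}, for $t>0$ each of the statements ``$tB$ admits a figure'' and
``$tB$ admits an ellipsoidal figure'' is equivalent to $t\in T$.

Observe that strict points persist. If $y$ is a strict point of $\C(t_0B)$, then
by continuity
\[
\frac{1-t\tr B}{1-t_0\tr B}\,y\in\C(tB)
\]
for all $t>0$ close to $t_0$. The same argument applies at $t_0=0$. Take $y$
with $\sum y_i=1$ which has one value on $P$ and a larger value on $N$. By Lemma
\ref{lem:Phi}\,(i) and $\sum y_i(\Phi_i-1)=0$, we have $\Phi_j(y)<1$ for
$j\in N$. Hence $T$ contains all small $t>0$.

If $y\in\C(tB)$, then $y_j>t|b_j|$ for $j\in N$, so
\[
1-t\tr B=\sum_iy_i>t\sum_{j\in N}|b_j| .
\]
This means $t\sum_{i\in P}b_i<1$, and $T$ is bounded. By Lemma
\ref{lem:compact} it has a largest element $t^*$. In particular there is no
figure for $t>t^*$.

Since strict points persist, $\C(t^*B)$ has none. The midpoint of two different
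points of $\C(t^*B)$ would be strict, by the strict convexity of the $F_j$. So
$\C(t^*B)$ consists of a single point $y^*$. By Lemma \ref{lem:point}, every
figure for $t^*B$ is a translate of a dilate of $E(y^*)$.
\hfill$\square$

\vskip 3mm
Note that $y^*\in\C_0(t^*B)$. So the axes of the limiting ellipsoid which
correspond to positive eigenvalues are equal, and they are longer than the
others.

\subsection{The classical limits}

The gravitational potential of a body $D\subset\R^3$ of density $\rho$ is
$4\pi G\rho\,V(D)$. We start with rigid rotation, where $B$ is given by
\eqref{eq:intro:2}.

\begin{corollary}
\label{cor:rotation}
The angular velocity of a bounded, homogeneous, self-gravitating liquid in
rigidly rotating equilibrium satisfies
\begin{equation}
\label{eq:maclaurin}
\frac{\omega^2}{\pi G\rho}\leq
\max_{\lambda>0}\ \frac{2(3+\lambda^2)\arctan\lambda-6\lambda}{\lambda^3}
=0.4493\ldots
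\end{equation}
Equality holds only for the oblate spheroid whose axes are in the ratio
$\sqrt{1+\lambda^2}:1$, where $\lambda=2.529\ldots$ is the point of maximum.
\end{corollary}

\begin{proof}
Let $B=\diag(1,1,0)$. The limiting ellipsoid has $y_1=y_2<y_3$. Put
$y_3=(1+\lambda^2)y_1$. For the matrix $tB$ the equation $F_1=F_3$ reads
\[
t=y_1(\Phi_1-\Phi_3)=\frac12\int_0^1\frac{1-3u^2}{1+\lambda^2u^2}\,du
=\frac{(3+\lambda^2)\arctan\lambda-3\lambda}{2\lambda^3}.
\]
So $t^*$ is a value of this function. By Proposition \ref{prop:ellipsoid}, every
positive value of the function belongs to $T$. Hence $t^*$ is its maximum. Now
take $t=\omega^2/(4\pi G\rho)$ in Theorem \ref{thm:main}\,(iii).
\end{proof}

The corollary applies to rings, and to any number of bodies of equal density
which rotate together.

We turn to tides. A small satellite of density $\rho$ which moves on a circular
orbit with angular velocity $\omega$, and keeps one face towards its planet, is
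described in the tidal approximation by
\[
B=\frac{\omega^2}{4\pi G\rho}\,\diag(3,0,-1).
\]
This is Roche's problem. In Jeans' problem the body does not rotate, and
\[
B=\frac{\mu}{4\pi G\rho}\,\diag(2,-1,-1),
\]
where $\mu=Gm_0/d^3$ is the tidal strength of a mass $m_0$ at distance $d$.
Each matrix has one positive eigenvalue, so Theorem \ref{thm:main}\,(iii)
applies. The numerical values of $t^*$ are those computed for ellipsoids in
\cite[Ch.~8]{Cha}.

\begin{corollary}
Every figure of equilibrium in Roche's problem satisfies
\[
\omega^2\leq0.09009\ldots\,\pi G\rho,
\]
and every figure in Jeans' problem satisfies $\mu\leq0.1255\ldots\,\pi G\rho$.
In each case equality holds only for the limiting ellipsoid.
\end{corollary}

For a planet of radius $R$ and density $\rho'$, the first bound says that no
homogeneous liquid satellite of any shape is in equilibrium at a distance less
than $2.455\ldots R\,(\rho'/\rho)^{1/3}$.

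In the plane, a patch $D$ of vorticity $\zeta>0$ in a pure strain of rate $e>0$
has the stream function $\zeta V(D)+\frac e2(x_1^2-x_2^2)$. The patch is steady
when this function is constant on each boundary curve. If the components of $D$
are simply connected, this says that $D$ is a figure for
$B=(e/\zeta)\diag(1,-1)$.

\begin{corollary}
A steady vortex patch with simply connected components in a pure strain
satisfies
\[
\frac e\zeta\leq\max_{0<r<1}\frac{r(1-r)}{(1+r)(1+r^2)}=0.1501\ldots,
\]
with equality only for the limiting ellipse of Moore and Saffman.
\end{corollary}

\begin{proof}
Let $y_1+y_2=1$ and $r=\sqrt{y_1/y_2}$. Then $y_1\Phi_1=r/(1+r)$ and
$y_1=r^2/(1+r^2)$. For the matrix $t\diag(1,-1)$, the equation $F_1=1$ becomes
\[
t=\frac r{1+r}-\frac{r^2}{1+r^2}=\frac{r(1-r)}{(1+r)(1+r^2)},
\]
and it implies $F_2=1$ by \eqref{eq:sum}. We conclude as in Corollary
\ref{cor:rotation}.
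\end{proof}

\begin{remark}
In the plane the conclusion is complete: every $B$ which admits a figure of
equilibrium admits an elliptical one. If $B$ has at most one positive
eigenvalue, this is Theorem \ref{thm:main}\,(ii). If both eigenvalues are
positive, take $y=(r^2,1)$. Then
\[
F_1-F_2=\frac{1-r}{r(1+r)}-\frac{b_1}{r^2}+b_2
\]
is negative for small $r$ and positive for large $r$, so it has a zero. We do
not know whether the same statement holds for every $B$ when $n\geq3$.
\end{remark}

\end{document}
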